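\documentclass[leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{itheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\def\Q{{\mathbb Q}} \def\Z{{\mathbb Z}} \def\R{{\mathbb R}}
\def\PP{{\mathbb P}} \def\E{{\mathbb E}}
\def\p{{\mathfrak p}} \def\fP{{\mathfrak P}} \def\K{{\mathcal K}}
\def\cd{\mathop{\rm cd}\nolimits} \def\vcd{\mathop{\rm vcd}\nolimits}
\def\Sp{\mathop{\rm Sp}\nolimits} \def\Spec{\mathop{\rm Spec}\nolimits}
\def\freep{\mathop{\hbox{\Large$\ast$}}\limits}
\title{\bf The profinite form of Riemann's existence theorem for number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\footnotesize{\sc Abstract}: Let $T\supset S$ be sets of places of a number field $k$. We prove that $G(k_T|k_S)$ is the free profinite product of its inertia groups whenever the prime numbers invertible in ${\cal O}_{k,S}$ have positive upper density. This was known when $S$ contains all but finitely many places. Nothing is assumed about the real places.}

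\section{Introduction}

If points are removed from a disc, the fundamental group becomes the free product of the local groups at the punctures. For a number field $k$ and a set $S$ of places, the role of the disc is played by the maximal extension $k_S$ of $k$ unramified outside $S$. The question is then whether, for $T\supset S$, the group $G(k_T|k_S)$ is the free product of its inertia groups.

For pro-$p$-extensions with $S$ containing the primes above $p$, the answer is yes. This goes back to Neukirch \cite{Nk} and Neumann \cite{N}, see \cite{NSW}, (10.5.1), and was completed at $p=2$ by Schmidt \cite{S}. Further pro-$p$ versions are due to Schmidt \cite{S2} for suitable finite tame sets and to Ivanov \cite{I} for stable sets. For the full profinite group, the answer was known if $S$ contains almost all places, by the theorems of Fried, Haran and V\"olklein \cite{FHV} and Pop \cite{P}. The general question is raised in \cite{S}, \S6.

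We write $G_v\supset I_v$ for the absolute Galois group of $k_v$ and its inertia group, with $I_v=G_v$ if $v$ is archimedean. \emph{Density} always means upper Dirichlet density.

\begin{itheorem}\label{ret}
Let $k$ be a number field and $T\supset S$ sets of places of $k$. Assume that the prime numbers invertible in ${\cal O}_{k,S}$ have positive density. Then, for a suitable continuous choice of prolongations, the natural homomorphism
\[
\freep_{\p\in T\smallsetminus S(k_S)} I_\p\longrightarrow G(k_T|k_S)
\]
is an isomorphism. The free product is taken in the category of all profinite groups.
\end{itheorem}

For instance, let $S$ consist of the primes in one reduced residue class. Then $G(\Q_{S\cup\{\infty\}}|\Q_S)$ is a free profinite product of groups of order $2$, indexed by a Cantor set.

Theorem \ref{ret} follows from a statement about arbitrary normal subgroups of the local groups. Pop's theorem on totally $S$-adic numbers is the case in which $N_v=G_v$ for finitely many $v$ and $N_v=1$ otherwise.

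\begin{itheorem}\label{gen}
Let $P$ be a set of prime numbers of positive density. For each place $v$ of $k$ let $N_v$ be a closed normal subgroup of $G_v$. Assume that $N_v\subset I_v$ for almost all $v$, and that $N_v=1$ for $v$ above $P$. Let $\K$ be the fixed field of the closed normal subgroup of $G(\bar k|k)$ generated by the $N_v$. Then:
\begin{description}
\item{\rm(i)} The decomposition group of $v$ in $\K|k$ is $G_v/N_v$.
\item{\rm(ii)} For a suitable continuous choice of prolongations, $G(\bar k|\K)$ is the free profinite product of the groups $N_\p$, where $\p$ runs through the places of $\K$.
\end{description}
\end{itheorem}

We obtain information on $G_S=G(k_S|k)$ at every prime number $\ell$, invertible or not. Results of this kind were proved for stable sets in \cite{I}. Local realization at the primes of certain finite sets $S$ is due to Chenevier and Clozel \cite{CC}.

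\begin{itheorem}\label{coh}
Let $S$ be as in theorem \ref{ret}.
\begin{description}
\item{\rm(i)} The decomposition group of $v$ in $G_S$ is $G_v$ if $v\in S$, and $G_v/I_v$ otherwise.
\item{\rm(ii)} We have $\cd_\ell G_S=2$, unless $\ell=2$ and $S$ contains a real place. In that case $\cd_2G_S=\infty$ and $\vcd_2G_S=2$.
\item{\rm(iii)} If $S$ contains the real places, then $H^i(G_S,A)\cong H^i_{et}(\Spec{\cal O}_{k,S},A)$ for all $i$ and all finite $G_S$-modules $A$.
\end{description}
\end{itheorem}

\begin{itheorem}\label{free}
In theorem \ref{ret}, assume that $T\smallsetminus S$ contains a finite place and no real place. Then $G(k_T|k_S)$ is a free profinite group of countably infinite rank.
\end{itheorem}

The arithmetic input concerns points on curves. Let $C$ be a smooth, projective, geometrically connected curve over a number field $K$. A \emph{system of local conditions} on $C$ assigns to every place $w$ of $K$ a Galois extension $L_w|K_w$ and a nonempty, open, Galois-stable set $\Omega_w\subset C(L_w)$. For almost all $w$ we require that $L_w$ is the maximal unramified extension $K_w^{nr}$ and that $\Omega_w=C(K_w^{nr})$. A point of $C(\bar K)$ is \emph{good at $w$} if every $K$-embedding $\bar K\to\bar K_w$ sends it into $\Omega_w$.

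\begin{itheorem}\label{points}
Let $P$ be a set of prime numbers of positive density. For every system of local conditions on $C$ there is a point of $C(\bar K)$ which is good at all places, except for finitely many lying above $P$.
\end{itheorem}

\noindent{\bf Remarks:} 1. By removing finitely many primes from $P$, one can keep the exceptional places away from any given finite set.

\smallskip\noindent
2. All five theorems also hold for suitable arbitrarily thin infinite sets, see section \ref{closing}. We do not decide the case of finite $S$ and $T$, where \cite{S} expects a negative answer.

\medskip
An isomorphism of pro-$p$-groups can be recognized on $H^1$ and $H^2$. Here we must instead solve embedding problems with arbitrary finite kernel and with conditions at infinitely many places. The passage from embedding problems to free products is in the spirit of \cite{FHV} and \cite{P}.

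Theorem \ref{points} is modelled on the theorem of Moret-Bailly \cite{MB}, which controls the local field of definition at finitely many places only. To prove it, we make the branch points of a map $C\to\PP^1$ rational by an induction like Belyi's \cite{Be}, keeping a good fibre at every place. Versions of Belyi's induction with restricted ramification indices occur in \cite{BT} and \cite{BQ}. We then specialize, using the work of Green, Tao and Ziegler. Their theorem was applied to covers with rational branch points by Bary-Soroker and Schlank \cite{BS}, and section \ref{lin} is close to Matthiesen's work \cite{M} on multiplicative functions.

\section{Free products of local groups}\label{prelim}

We fix notation in the situation of theorem \ref{gen}. See \cite{NSW}, chap.\,IV, \S3, and \cite{S}, \S2, for free products of bundles.

Put $G=G(\bar k|k)$ and $N=G(\bar k|\K)$. A place $\fP$ of $\bar k$ above $v$ gives subgroups $N_\fP\subset G_\fP\subset G$ corresponding to $N_v\subset G_v$. For a Galois extension $M|k$, the places of $M$ above $v$ form a profinite space. Let $\Sp(M)$ be the one-point compactification of the disjoint union of these spaces. We call the extra point $\eta$ and put $N_\eta=1$.

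Let $X=\Sp(\K)$. The projection $\Sp(\bar k)\to X$ has continuous sections, because each map $G/G_\fP\to G/NG_\fP$ has. For such a section $s$, the set
\[
{\cal N}_s=\{(g,x)\mid g\in N_{s(x)}\}\subset G\times X
\]
is closed. Its free product $\Phi_s$ is characterized as follows. Homomorphisms $\beta$ from $\Phi_s$ to a finite group $B$ correspond to continuous maps ${\cal N}_s\to B$ whose restrictions $\beta_x:N_{s(x)}\to B$ are homomorphisms. Continuity at $\eta$ means that $\beta_x=1$ above almost all places of $k$. The group $\Phi_s$ is second countable and is topologically generated by its factors. Theorem \ref{gen}(ii) asserts that the natural map
\[
\phi_s:\Phi_s\longrightarrow N
\]
is bijective for some $s$.

If $n:X\to N$ is continuous, then $ns$ is again a section. Conjugation identifies $\Phi_{ns}$ with $\Phi_s$, and $\phi_{ns}$ becomes $(g,x)\mapsto n(x)gn(x)^{-1}$.

\section{Linear forms and products of two primes}\label{lin}

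The density hypothesis is used only through the following statement.

\begin{proposition}\label{forms}
Let $P$ have positive density. There are coprime positive integers $c,q$ and an $\varepsilon>0$ with the following property.

Let $\psi_1,\dots,\psi_m:\Z^2\to\Z$ be affine functions with pairwise independent linear parts $\dot\psi_i$. Assume that all their values are congruent to $c$ modulo $q$, and that no prime divides all values of $\prod\psi_i$. Let ${\cal C}\subset\R^2$ be an open cone containing a vector at which all $\dot\psi_i$ lie in $(1,1+\varepsilon)$. Then, for every $Y$, there is an $n\in{\cal C}\cap\Z^2$ such that each $\psi_i(n)$ is a product of two primes of $P$ greater than $Y$.
\end{proposition}

In this section $N$ denotes a large real number and $\Lambda$ the von Mangoldt function. A \emph{nilsequence} is a sequence $\theta(n)=F(g(n)\Gamma)$, where $g$ is a polynomial sequence in a connected, simply connected nilpotent Lie group and $\Gamma$ is a lattice. It may depend on $N$, but the nilmanifold, the degree and a bound for the Lipschitz norm of $F$ are fixed.

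Put $W=w!$. We call a family of functions \emph{negligible} if its mean value against nilsequences tends to zero when first $N\to\infty$ and then $w\to\infty$. We use four known facts.

\begin{description}
\item{(A)} The functions $\frac{\varphi(W)}W\Lambda(Wn+b)-1$, with $b$ prime to $W$, are negligible. Indeed, their Gowers norms tend to zero by the asymptotic formula for linear patterns of primes (\cite{GT1}, \cite{GT2}, \cite{GTZ}). Hence $\Lambda-\Lambda_W$ is negligible, where $\Lambda_W=\frac W{\varphi(W)}1_{(n,W)=1}$.

\item{(B)} (Factorization: \cite{GT3}, and \cite{GTZ}, App.\,D.) After passing to a subsequence of $N$, and up to an arbitrarily small uniform error, a nilsequence on $[1,4N]$ has the following form. There is a fixed finite partition by residue classes of $n$ and intervals for $n/N$. On each part the nilsequence is a constant plus a nilsequence with $\int F=0$ and with $g$ asymptotically totally equidistributed. We call nilsequences of the latter kind \emph{equidistributed}.

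\item{(C)} (Type II estimate: \cite{GT2}, \S3.) Let $\theta$ be equidistributed and $N^{1/3}\ll A\ll N^{2/3}$. Then $\sum_{a\le2A,\,b\le2N/A}u(a)v(b)\theta(ab)=o(N)$ for bounded $u,v$.

\item{(D)} (Transference: \cite{GT1}, 6.4, 7.1, 10.1, with \cite{GTZ}.) Let $0\le f_i\ll\frac{\varphi(W)}W\log N$, where $f_i(n)=0$ if $Wn+b_i$ has a prime factor below $N^{1/3}$. Let $\rho_i$ be bounded and $f_i-\rho_i$ negligible. Then $\prod f_i(\dot\psi_i(n))$ and $\prod\rho_i(\dot\psi_i(n))$ have asymptotically the same mean over the lattice points in the dilate by $N/W$ of a fixed disc.
\end{description}

For (D), note that the majorant of \cite{GT1}, App.\,D, is built from a truncated divisor sum. It is therefore as large on integers without small prime factors as on primes. Its local factors depend only on the set of prime divisors of $W$.

\begin{proof}[Proof of proposition \ref{forms}]
\emph{Step 1: a weight with a continuous limit density.} There are $\delta>0$ and arbitrarily large $X$ with $\sum_{p\in P,\,X<p\le X^{3/2}}1/p\ge\delta$. Let $\alpha$ be the restriction of $\Lambda$ to these primes. Then $\sum(\alpha*\alpha)(n)/n\ge\delta^2\log^2X$. So some interval $(N,2N]$ with $X^2\le N\le X^3$ contributes $\gg\log N$ to this sum.

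Let $\alpha_j$ and $\beta_j$ be the restrictions of $\alpha$ to $(2^j,2^{j+1}]$ and to $(2^{-j-1}N,2^{-j+1}N]$. Put
\[
f=\frac1{\log N}\sum_j\alpha_j*\beta_j .
\]
This sum has $O(\log N)$ nonzero terms. The function $f$ is supported on integers in $(N/2,4N]$ which are products of two primes of $P$ greater than $N^{1/3}$. Moreover $f\ll\log N$ and $\sum f(n)/n\asymp1$.

Give the point $(n,n/N)$ the mass $f(n)/n$. Along a subsequence, these measures converge to a nonzero measure $\mu$ supported on the compact group $\hat\Z^\times\times\R_{>0}/16^\Z$. By the prime number theorem in progressions, any finite set of characters $\omega(a)=\chi(a)a^{it}$ of this group is asymptotically orthogonal on $(A,16A]$ for the weight $\Lambda(a)/a$. Bessel's inequality gives
\[
\sum_\omega\Big|\sum_a\alpha_j(a)\omega(a)/a\Big|^2\le(\log16)^2+o(1),
\]
uniformly in $j$, and likewise for $\beta_j$. By Cauchy--Schwarz, the Fourier coefficients of $\mu$ are absolutely summable. Hence there is a continuous function $\rho\ge0$ on $\hat\Z^\times\times[\frac12,4]$, not identically zero, such that
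\begin{equation}\label{major}
\frac1N\sum_{n\equiv b\,(M),\ n/N\in I}f(n)\longrightarrow\int_{u\equiv b\,(M)}\int_I\rho(u,t)\,dt\,du
\end{equation}
for every fixed residue class and every interval $I\subset[\frac12,4]$. Choose $c,q,\varepsilon,\tau$ and $\kappa>0$ such that $\rho(u,t)\ge\kappa$ for $u\equiv c\bmod q$ and $\tau<t<(1+\varepsilon)\tau$.

\smallskip
\emph{Step 2: equidistributed nilsequences.} Let $\theta$ be equidistributed. We claim that $\sum f(n)\theta(n)=o(N)$, the sum being restricted as in (\ref{major}).

Split the two factors of $n$ into residue classes and short intervals. It then suffices to bound the mean of $u(a)v(b)\theta(ab)$ over the range in (C), for $|u|,|v|\le\Lambda$. By two applications of Cauchy--Schwarz, the fourth power of its absolute value is
\[
\ll\E\,\Lambda(a)\Lambda(a')\Lambda(b)\Lambda(b')\,
\theta(ab)\overline{\theta(a'b)}\,\overline{\theta(ab')}\theta(a'b').
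\]
In each single variable, the product of the $\theta$'s is a nilsequence. By (A) we may replace the four factors $\Lambda$ successively by $\Lambda_{W'}$. The error is as small as we please for a large fixed factorial $W'$. The weights are now bounded, and for fixed $a',b'$ the mean is $o(1)$ by (C). This proves the claim. The same claim for $\Lambda$ in place of $f$ follows from (A), since $\Lambda_{W'}$ is periodic.

\smallskip
\emph{Step 3: counting.} Let $\rho_b(t)$ be the mean of $\rho(u,t)$ over $u\equiv b\bmod W$. For a nilsequence $\theta$, consider
\[
\frac{\varphi(W)}N\sum_{n\equiv b\,(W),\ N/2<n\le4N}\big(f(n)-\rho_b(n/N)\Lambda(n)\big)\theta(n).
\]
By (B) and step 2, we may replace $\theta$ by a bounded step function of $n/N$ and of a residue class of $n$. By (\ref{major}) and the prime number theorem, the upper limit is then bounded by a constant times the oscillation of $\rho$ on classes modulo $W$. This tends to zero as $w\to\infty$. Using (A) once more, we see that
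\[
\tfrac{\varphi(W)}Wf(Wn+b)-\rho_b(Wn/N)
\]
is negligible.

Choose $n_0$ such that all $b_i=\psi_i(n_0)$ are prime to $W$. Then $\psi_i(n_0+Wn)=W\dot\psi_i(n)+b_i$ and $b_i\equiv c\bmod q$. Apply (D) to a closed disc in $\cal C$ on which all $\dot\psi_i$ lie in $(\tau,(1+\varepsilon)\tau)$. For large $w$ and then large $N$, the mean of $\prod_i\frac{\varphi(W)}Wf(\psi_i(n_0+Wn))$ is at least $\kappa^m/2$. The proposition follows.
\end{proof}

\section{Proof of theorem \ref{points}}

We regard $C$ as a curve over $\Q$. For a place $v$ of $\Q$ we have $C\otimes\Q_v=\coprod_{w|v}C_{K_w}$. A divisor on this curve, or on one of the $C_{K_w}$, is called \emph{good} if it is reduced and effective and its geometric points lie in the sets $\Omega_w$.

For a finite morphism $\pi:C\to\PP^1_\Q$, let $U_v(\pi)$ be the set of $t\in\PP^1(\Q_v)$ whose fibre is good. This set is open. We call $\pi$ \emph{admissible} if its ramification indices are at most $2$ and $U_v(\pi)\neq\varnothing$ for \emph{every} $v$.

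The \emph{contact} of two points $(x:y)$ and $(x':y')$ of $\PP^1(\Q_p^{nr})$, written in primitive coordinates, is $v_p(xy'-x'y)$. The first lemma is standard, cf.\ \cite{Bk}.

\begin{lemma}\label{spec}
Let $\pi$ have ramification indices at most $2$ and branch locus $D$. For almost all $p$, the geometric points of $D$ are defined over $\Q_p^{nr}$ and are distinct modulo $p$, and the following holds. If $t\in\PP^1(\Q_p^{nr})\smallsetminus D$ has even contact with all points of $D$, then the points above $t$ lie in the sets $\Omega_w$.
\end{lemma}

\begin{proof}
For almost all $p$, the map $\pi$ extends to a finite flat map of smooth models which is \'etale away from the closure of $D$, and the points above $D$ remain distinct modulo $p$. If $t$ does not meet $D$, its fibre is \'etale. Otherwise, each point of the fibre lies in a residue disc on which $\pi$ is given by $z\mapsto z$ or $z\mapsto z^2$, in suitable coordinates over the completion of $\Z_p^{nr}$. For odd $p$, elements of even valuation are squares. So the points of the fibre are defined over $\Q_p^{nr}$.
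\end{proof}

\begin{lemma}\label{start}
An admissible morphism exists.
\end{lemma}

\begin{proof}
Let $g$ be the genus and $\cal L$ a very ample line bundle. We claim that, for sufficiently divisible $n$, the system $|{\cal L}^n|$ has a good member over $K_w$ for every $w$.

Good members of base point free systems can be moved off any finite set, and so they can be added. A fixed reduced member of $|{\cal L}|$ is good at almost all $w$. Thus it suffices to treat a single $w$, where we argue as in \cite{MB}. Adding distinct closed points from $\Omega_w$, we find a good divisor $E$ of degree $n\deg{\cal L}\ge2g$. The classes of the good divisors near $E$ cover $[E]+{\cal U}$, for some neighbourhood $\cal U$ of $0$ in the compact group ${\rm Jac}(C)(K_w)$. For some $m\ge1$ we have $m([{\cal L}^n]-[E])\in{\cal U}$. Then ${\cal L}^{mn}$ is the class of $(m-1)E+E'$ with $E'$ good. This proves the claim.

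Take such an $n$ with $\deg{\cal L}^n\ge2g+2$. Choose a section $s_\infty$ with reduced divisor. This divisor is good above all $v$ outside a finite set $\Sigma$. By weak approximation, choose a section $s_0$ whose divisor is good above $\Sigma$. The sections with a triple zero have codimension at least $2$. So we may assume that the pencil spanned by $s_0,s_\infty$ contains none of them and has no base point. Then $\pi=s_0/s_\infty$ is admissible.
\end{proof}

\begin{proposition}\label{fold}
There is an admissible morphism whose branch points lie in $\PP^1(\Q)$.
\end{proposition}

\begin{proof}
Let $\pi$ be admissible with branch locus $D\not\ni\infty$, and write $U_v=U_v(\pi)$. Let $g\in\Q[z]$ be the monic polynomial of a closed point of $D$ of maximal degree $n\ge2$. We construct a map $f:\PP^1\to\PP^1$ such that $f\circ\pi$ is admissible, has fewer branch points of degree $n$, and has none of larger degree. The proposition then follows by induction.

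Put $r=\lceil n/2\rceil$. Let $F=g$ if $n$ is even. If $n$ is odd, let $F=(z-a)g$, where $a\in\Q\smallsetminus D$ is chosen in step 1. For $h$ of degree at most $r$, put
\[
f=h^2/F,\qquad J(h)=2h'F-hF',\qquad\hbox{so that}\quad f'=hJ(h)/F^2 .
\]
Note that $\deg J(h)\le3r-2$.

\smallskip
\emph{Step 1: the choice of $a$.} Let $n$ be odd and put $\nu(z)=z-2rF(z)/F'(z)$. This function fixes the roots of $F$, so it is not constant. We choose $a$ such that $\nu(\Q_v)$ meets $U_v$ for all $v$.

Let $\Sigma_0\ni\infty$ be a finite set such that, for $p\notin\Sigma_0$, lemma \ref{spec} applies, $D$ is $p$-integral and $p>2r(\deg D+1)$. Choose $a$ lying in $U_v$ for all $v\in\Sigma_0$. Since $\nu(a)=a$, only the primes $p\notin\Sigma_0$ at which $a$ meets $D$ remain.

At such a prime, $F$ is integral and has at least two simple roots modulo $p$. So for each $d\in D$ the polynomial $(z-d)F'-2rF$ is nonzero modulo $p$, and so is $F'$. Some $b\in\Z_p$ is a root of none of these modulo $p$. Then $\nu(b)$ does not meet $D$, and hence lies in $U_p$.

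\smallskip
\emph{Step 2: general $h$.} There is a dense open set $\cal H$ of polynomials $h$, stable under scaling, on which the following holds.
\begin{description}
\item{(a)} $\deg h=r$, $\deg J(h)=3r-2$, the product $hJ(h)F$ is squarefree, and $hJ(h)$ has no zero on $D$.
\item{(b)} For any $r$ roots of $J(h)$, the $r$ linear forms which send $\tilde h$ to the values of $J(\tilde h)$ at these roots are independent.
\end{description}
The linear map $J$ is injective. Its image is a linear system of degree $3r-2$ without base points, because $F$ is squarefree and $J(z^{r-1})$ has degree $3r-2$. Bertini's theorem gives (a). For $r=1$, (b) is clear.

Let $r\ge2$ and let $\xi$ be a root of $F$. The members of the system which vanish at $\xi$ are the $J(h)$ with $h(\xi)=0$. They have no other common zero on $\PP^1$, and $J(z-\xi)$ has a simple zero at $\xi$. So the system maps $\PP^1$ birationally onto a nondegenerate curve in $\PP^r$. Now (b) is the general position theorem (\cite{ACGH}, III, \S1).

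By (a), the map $f$ has ramification indices at most $2$ and is unramified at $D$. So $f\circ\pi$ has ramification indices at most $2$.

\smallskip
\emph{Step 3: almost all places, independently of $h$.} Let $\Sigma\ni\infty$ be a finite set outside which lemma \ref{spec} applies, and outside which the points of $D\cup\{F=0\}$ are integral and distinct modulo $p$. Let $p\notin\Sigma$ and let $h\in{\cal H}(\Q)$ be arbitrary.

If $t\in\Q_p$ has large absolute value, then $f^{-1}(t)$ consists of one point $z_\xi\in\Q_p(\xi)$ near each root $\xi$ of $F$. Since $F'(\xi)$ is a unit,
\[
v_p(z_\xi-\xi)=2v_p(h(\xi))-v_p(t).
\]
If we take $v_p(t)$ even, lemma \ref{spec} shows that $t\in U_p(f\circ\pi)$.

\smallskip
\emph{Step 4: the places in $\Sigma$.} Put $j=3r-1-n$. Thus $j=r-1$ for even $n$ and $j=r$ for odd $n$. For $v\in\Sigma$ choose $z_0\in U_v\cap\Q_v$ with $F(z_0)\neq0$. We have
\[
J((z-z_0)^r)=(z-z_0)^{r-1}Q,\qquad Q=2rF-(z-z_0)F',\qquad Q(z_0)\ne0.
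\]
If $n$ is odd, then $Q=(z_0-\nu)F'$. By step 1 we may then arrange that $Q$ has a simple root in $\Q_v$. Coprime factorizations persist under small perturbations. So, in both cases, $J(h)$ has a factor of degree $j$ over $\Q_v$ for all $h$ near $(z-z_0)^r$.

Choose $h_v=\prod(z-z_i)\in\cal H$ with all $z_i\in U_v$ near $z_0$. Let $R_v$ be a monic factor of $J(h_v)$ of degree $j$. At $z_i$, the function $h_v^2/F$ has a double zero whose leading coefficient lies in $F(z_0)\Q_v^{\times2}$. Let $t_v$ be a small element of this square class. Then $h_v^2-t_vF$ has $2r$ distinct roots in $U_v$. This remains true for all $h$ near $h_v$, and it implies $t_v\in U_v(f\circ\pi)$.

\smallskip
\emph{Step 5: approximation.} Choose a monic $R\in\Q[z]$ of degree $j$ close to all $R_v$. The condition $R\mid J(h)$ is a system of $j$ linear equations in $h$. By (b), it has rank $j$ at $R_v$. So its space of solutions over $\Q_v$ contains points near $h_v$. Weak approximation in this rational vector space gives an $h\in{\cal H}(\Q)$ near all $h_v$ with $R\mid J(h)$.

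By steps 2--4, the map $f\circ\pi$ is admissible. It is branched only at $0$, at $f(D)$, and at the images of the roots of $R$ and of $J(h)/R$. These two polynomials have degrees $j\le n-1$ and $n-1$. Finally, $f$ sends the roots of $g$ to $\infty$.
\end{proof}

Now we prove theorem \ref{points}. Let $c,q,\varepsilon$ be as in proposition \ref{forms} and let $\pi$ be as in proposition \ref{fold}. One more double cover will let us meet the congruence condition modulo $q$.

Choose a rational point lying in $U_v(\pi)$ for all $v\mid q\infty$. By lemma \ref{spec}, it lies in $U_v(\pi)$ for almost all $v$. Choose a second rational point, not a branch point, lying in $U_v(\pi)$ for the remaining $v$. Change the coordinate so that these two points become $0$ and $\infty$.

The square $\pi^2$ of the function $\pi$ has ramification indices at most $2$. Its branch points are $0$, $\infty$ and some nonzero rational squares $d$. Let $L_1,\dots,L_m$ be the corresponding linear forms $x$, $y$, $dy-x$. Let $\Sigma$ be a finite set containing the divisors of $q\infty$, the primes $\le m$, and the primes excluded by lemma \ref{spec} for $\pi^2$.

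For $v\in\Sigma$ choose a nonzero square $t_v\in U_v(\pi^2)$. Take it very small if $0\in U_v(\pi)$, and very large otherwise. Put $\xi_v=(t_v,1)$. Then all $L_i(\xi_v)$ are squares up to sign, and they are squares if $v\mid q\infty$. So there are rational $\Sigma$-units $\lambda_i$ such that $L_i(\xi_p)/\lambda_i^2\in\Z_p^\times$ for all finite $p\in\Sigma$.

By the prime number theorem in progressions, we find distinct primes $r_i\notin\Sigma$ such that the forms
\[
\ell_i=L_i/(\lambda_ir_i)^2
\]
have two properties. First, $\ell_i(\xi_p)\equiv1\bmod q\Z_p$ for $p\mid q$. Second, the ratios of the positive numbers $\ell_i(\xi_\infty)$ are less than $1+\varepsilon$. Replace $\xi_p$ by $c\xi_p$ for $p\mid q$. For $p=r_i$, choose a primitive vector $\xi_p\in\Z_p^2$ with $v_p(L_i(\xi_p))=2$. Then all $\ell_j(\xi_p)$ are units.

Consider the vectors in $\Q^2$ which are congruent to $\xi_p$ modulo a high power of $p$ for all finite $p\in\Sigma\cup\{r_1,\dots,r_m\}$, and which are integral at the other primes. They form a coset of a lattice. On this coset the $\ell_i$ take integer values congruent to $c$ modulo $q$, and their product has no fixed prime divisor.

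Apply proposition \ref{forms} to a thin cone around $\xi_\infty$. We obtain a large vector $(x,y)$ in the coset such that the integers $\ell_i(x,y)$ are composed of primes from $P$. The point $t=x/y$ lies in $U_v(\pi^2)$ for $v\in\Sigma$. At a prime $p\notin\Sigma$ dividing no $\ell_i(x,y)$, its contacts with the branch points are $0$ or $2$, so $t\in U_p(\pi^2)$. Any point of $C$ above $t$ is as required. This proves theorem \ref{points}.\qed

\section{Proof of theorem \ref{gen}}

We return to the notation of section \ref{prelim}. We call a place \emph{special} if it is archimedean or if $N_v\not\subset I_v$. Let $K\subset\K$ be finite over $k$. A finite extension of $K$ lies in $\K$ if it is completely split at the special places and unramified outside $P$.

\begin{lemma}\label{local}
We have $N\cap G_\fP=N_\fP$ for all $\fP$. The space $X$ has no isolated points.
\end{lemma}

\begin{proof}
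Let $L|k_v$ be a finite Galois extension fixed by $N_v$. Apply theorem \ref{points} to $\PP^1_k$, taking for $\Omega_v$ the set of generators of $L$. At the other special places $v'$ take $\PP^1(k_{v'})$, and elsewhere take all unramified points. We obtain a subfield of $\K$ with completion $L$ at every place above $v$. This proves the first assertion, which is part (i) of the theorem.

Now let $w$ be a place of $K$. Apply theorem \ref{points} to $\PP^1_K$, asking for points rational over the completion at $w$ and at the special places. At one further place $w'$, take $\PP^1(K_{w'}^{nr})\smallsetminus\PP^1(K_{w'})$. We obtain a proper extension of $K$ in $\K$ in which $w$ splits completely. This proves the second assertion.
\end{proof}

Let $\rho:B\to A$ be a surjection of finite groups with kernel $E$, and let $\alpha:G_K\to A$ be a homomorphism. A \emph{local datum} at $\fP$ is an $E$-conjugacy class of homomorphisms $\gamma:N_\fP\to B$ lifting $\alpha$. An element $\sigma\in G_K$ carries it to the local datum at $\sigma\fP$ represented by
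\[
g\longmapsto b\,\gamma(\sigma^{-1}g\sigma)\,b^{-1},\qquad\hbox{where }\rho(b)=\alpha(\sigma).
\]

\begin{proposition}\label{emb}
Let $(c_\fP)$ be a $G_K$-invariant family of local data, trivial above almost all places of $K$. Then there are an open subgroup $H\subset G_K$ containing $N$ and a lift $\psi:H\to B$ of $\alpha|_H$ such that $E\subset\psi(H)$ and $\psi|_{N_\fP}\in c_\fP$ for all $\fP$.
\end{proposition}

\begin{proof}
Let $Z$ be the open subset of the projective space of $K[B]^2$ on which $B$ acts freely. Its complement has codimension at least $2$. Let $Y$ be the twist of $Z/E$ by $\alpha$. Thus $\sigma$ acts on $Y(\bar K)=Z(\bar K)/E$ by $[z]\mapsto[b\,\sigma z]$, where $\rho(b)=\alpha(\sigma)$. The variety $Y$ is smooth and geometrically connected. It is open in a projective variety, with complement of codimension at least $2$.

If $\sigma$ fixes $[z]$, there is a unique $\psi_z(\sigma)\in B$ above $\alpha(\sigma)$ with $\psi_z(\sigma)\,\sigma z=z$. This defines a lift $\psi_z$ of $\alpha$ on the stabilizer of $[z]$. Its $E$-conjugacy class depends only on $[z]$, and does so Galois-equivariantly. The same holds over $K_w$.

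Every lift $\gamma$ of $\alpha$ on a closed subgroup of $G_w$ is the restriction of some $\psi_z$. Indeed, by Hilbert's theorem 90, the fixed vectors of the semilinear action $\sigma\mapsto\gamma(\sigma)\sigma$ are Zariski dense. Moreover, the class of $\psi_z$ is locally constant on the points of $Y$ over the fixed field of this subgroup, because $Z\to Z/E$ is \'etale.

Let $\Sigma$ be a finite set of places of $K$ containing the special places and those at which $\alpha$ is ramified or the local datum is nontrivial. For each $e\in E$ choose a different place $w_e\notin\Sigma$ with $\alpha(G_{w_e})=1$. Define $\Omega_w$ as follows.
\begin{description}
\item{--} For $w\in\Sigma$, take the points of $Y$ fixed by $N_w$ for which $\psi_z|_{N_w}$ is the given datum.
\item{--} For $w=w_e$, take the points of $Y(K_w)$ for which $\psi_z$ is unramified and sends Frobenius to an $E$-conjugate of $e$.
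\item{--} For the other $w$, take the points of $Y(K_w^{nr})$ with $\psi_z(I_w)=1$.
\end{description}
These sets are nonempty, open and Galois-stable.

Fix a closed point $y_0$ of $Y$. It is good outside a finite set $\Sigma'$. Consider tuples of $\dim Y-1$ forms of large degree vanishing at $y_0$. By Bertini's theorem, a general tuple cuts out a smooth, projective, geometrically connected curve contained in $Y$. For $w\in\Sigma'$, some tuple over $K_w$ vanishes transversally at a point of $\Omega_w$. All nearby tuples then have a zero in $\Omega_w$ as well.

By weak approximation we therefore find such a curve $C$ over $K$ which meets every $\Omega_w$. Since $C$ is projective, the Chevalley--Weil theorem gives $C(K_w^{nr})\subset\Omega_w$ for almost all $w$. So we have a system of local conditions on $C$.

Theorem \ref{points} yields a point $[z]$ which is good at all $w_e$ and at all places with $N_w\neq1$. Let $H$ be its stabilizer and let $\psi=\psi_z$. Then $H$ contains all $N_\fP$, and $\psi$ induces the given data. The group $\psi(H)\cap E$ meets every conjugacy class of $E$, so it equals $E$ by Jordan's lemma.
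\end{proof}

\begin{lemma}\label{lift}
Let $s$ be a section. Let $\beta:\Phi_s\to B$, $\alpha:N\to A$ and $\rho:B\to A$ be surjections onto finite groups with $\rho\beta=\alpha\phi_s$. Then there is a surjection $\psi:N\to B$ with $\rho\psi=\alpha$ such that, for every $x\in X$, the maps $\psi|_{N_{s(x)}}$ and $\beta_x$ are conjugate under $E=\ker\rho$.
\end{lemma}

\begin{proof}
The $\beta_x$ are trivial outside a finite set $\Sigma$ of places of $k$. By compactness, we can choose successively open normal subgroups $U_0\supset U_1\supset U_2$ of $G$ with the following properties at the places above $\Sigma$.
\begin{description}
\item{(a)} $U_0\cap N\subset\ker\alpha$, and $\beta_x(g)=\beta_{x'}(g')$ whenever $x'\in U_0x$ and $g'\in gU_0$.
\item{(b)} $G_\fP\cap NU_1\subset N_\fP\,(G_\fP\cap U_0)$.
\item{(c)} $s(U_2x)\subset U_1s(x)$.
\end{description}
For (b) we use lemma \ref{local}. Extend $\alpha$ to $NU_0$, trivially on $U_0$. Let $K$ be the fixed field of $NU_2$.

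We claim that an element $\sigma\in G_K$ with $\sigma s(x)=s(x')$ carries the datum $[\beta_x]$ to $[\beta_{x'}]$. Only places above $\Sigma$ need an argument. By (c), we have $s(x')=us(x)$ with $u\in U_1$. By (a), the element $u$ carries $[\beta_x]$ to $[\beta_{x'}]$. By (b), we have $u^{-1}\sigma=nu_0$ with $n\in N_{s(x)}$ and $u_0\in G_{s(x)}\cap U_0$. Here $u_0$ fixes $[\beta_x]$ by (a). So does $n$, as one sees by taking $b=\beta_x(n)$. This proves the claim.

Consequently the $[\beta_x]$ extend to a $G_K$-invariant family of local data. Let $\psi:H\to B$ be given by proposition \ref{emb}. We have $\psi(H)=B$, since $E\subset\psi(H)$ and $\alpha(N)=A$. Hence $\psi(N)$ is normal in $B$. It contains a conjugate of the image of each $\beta_x$, and these images generate $B$. Thus $\psi(N)=B$.
\end{proof}

We now fix one section $s$ and put $\Phi=\Phi_s$. For a continuous map $n:X\to N$, let $\phi^n:\Phi\to N$ be the homomorphism belonging to the section $ns$.

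\begin{lemma}\label{approx}
Let $U\supset V$ be open normal subgroups of $N$, and let $R$ be an open normal subgroup of $\Phi$. Assume that $\phi^n$ maps $\Phi$ onto $N/U$. Then there are a continuous map $n'\equiv n\bmod U$ and an open normal subgroup $U'\subset V$ of $N$ such that $\phi^{n'}$ maps $\Phi$ onto $N/U'$ with kernel contained in $R$.
\end{lemma}

\begin{proof}
We first achieve surjectivity onto $N/V$. The image in $N/V$ of the factor at $x$ is locally constant in $x$. Partition $X$ into finitely many open sets on which it is a constant subgroup $H_i$. By lemma \ref{local}, each of these sets splits into $(U:V)$ nonempty open pieces. On these pieces, multiply $n$ by representatives of $U/V$.

The new image is generated by the $U$-conjugates of the $H_i$. It is normalized by $U$ and maps onto $N/U$, so it is normal in $N/V$. It therefore contains the images of all $N_\fP$, and hence equals $N/V$.

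So assume that $\phi^n$ maps onto $A=N/V$. Shrinking $R$, we may suppose that this map factors through $B=\Phi/R$. Apply lemma \ref{lift} to the section $ns$. For each $x$ there is an $e(x)\in E$ with
\[
e(x)\,\psi\big(n(x)gn(x)^{-1}\big)\,e(x)^{-1}=\beta_x(g)\qquad\hbox{for all }g\in N_{s(x)}.
\]
For a fixed element of $E$, this condition is open in $x$, because ${\cal N}_s$ is compact. So we may take $e$ locally constant. Since $\psi(V)=E$, it lifts to a locally constant map $u:X\to V$. Put $n'=un$ and $U'=\ker\psi$. Then $\psi\circ\phi^{n'}$ is the projection $\Phi\to\Phi/R$.
\end{proof}

Choose decreasing bases $(V_j)$ and $(R_j)$ of open normal subgroups of $N$ and $\Phi$. Start with $n_0=1$ and $U_0=N$, and apply lemma \ref{approx} repeatedly. We obtain $U_j\subset U_{j-1}\cap V_j$ and $n_j\equiv n_{j-1}\bmod U_{j-1}$ such that $\phi^{n_j}$ maps $\Phi$ onto $N/U_j$ with kernel in $R_j$.

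The $n_j$ converge uniformly to a continuous map $n$, and $\phi^n\equiv\phi^{n_j}\bmod U_j$ for all $j$. Hence $\phi^n$ is surjective, and its kernel lies in $\bigcap R_j=1$. This proves theorem \ref{gen}.\qed

\section{Proofs of the remaining statements}

For theorem \ref{ret}, apply theorem \ref{gen} with $N_v=1$ for $v\in S$ and $N_v=I_v$ for $v\notin S$. Then $\K=k_S$, and we obtain the case in which $T$ consists of all places. In general, $G(k_T|k_S)$ is the quotient of $G(\bar k|k_S)$ by the closed normal subgroup generated by the factors outside $T$. By the universal property, this quotient is the free product of the remaining factors.\qed

\bigskip
We turn to theorem \ref{coh}. Part (i) is theorem \ref{gen}(i). Put $N=G(\bar k|k_S)$ and $D_v=G_v/I_v$, and let $A$ be a finite $G_S$-module. The formula for the cohomology of a free product (\cite{S}, \S2) shows that restriction gives isomorphisms of $G_S$-modules
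\begin{equation}\label{coind}
H^j(N,A)\cong\bigoplus_{v\notin S}{\rm Coind}_{D_v}^{G_S}H^j(I_v,A)\qquad(j\ge1).
\end{equation}

Compare the cone of inflation from $G_S$ to $G$ with the direct sum, over $v\notin S$, of the cones of inflation from $D_v$ to $G_v$. These cones are computed by the rows $j\ge1$ of the Hochschild--Serre spectral sequences. By (\ref{coind}) and Shapiro's lemma, restriction is a quasi-isomorphism between them. Since $\cd D_v\le1$, we get exact sequences for $i\ge2$:
\begin{multline*}
H^i(G,A)\to\bigoplus_{v\notin S}H^i(G_v,A)\to H^{i+1}(G_S,A)\\
\to H^{i+1}(G,A)\to\bigoplus_{v\notin S}H^{i+1}(G_v,A).
\end{multline*}

By Poitou--Tate duality (\cite{NSW}, (8.6.10)), the first map is surjective, because $S$ contains a finite place. By the same theorem, $H^{i+1}(G,A)$ is the sum of the local groups at the real places. Therefore
\[
H^i(G_S,A)\cong\bigoplus_{v\in S\ {\rm real}}H^i(G_v,A)\qquad(i\ge3).
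\]
This gives the upper bounds in (ii). For the virtual dimension, pass to a finite subextension of $k_S$ in which the real places of $S$ become complex. The lower bounds follow from (i), since $\cd_\ell G_v=2$ for finite $v$ and $\cd_2G_v=\infty$ for real $v$.

For (iii), consider the localization sequence of $\Spec{\cal O}_{k_S,S}$ with respect to its generic point. By (i), the residue fields at the closed points are algebraically closed. So the local cohomology at such a point vanishes in degrees $0$ and $1$, and it equals $H^j(I_v,A)$ in degree $j+1\ge2$. By (\ref{coind}), the scheme has no higher cohomology with values in $A$. The Hochschild--Serre spectral sequence gives (iii).\qed

\bigskip
Finally, we prove theorem \ref{free}. By Iwasawa's criterion, it suffices to solve properly every finite embedding problem $B\to A$ whose kernel $E$ is a minimal normal subgroup. Above each place $v\in T\smallsetminus S$, our bundle is constant with fibre $I_v$. The given homomorphisms $I_v\to A$ are locally constant. They lift to $B$, since $I_v$ is projective.

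Choose a nonempty finite set of finite places in $T\smallsetminus S$ outside which these homomorphisms are trivial. Outside this set we use the trivial lift. Above it, lemma \ref{local} allows us to subdivide the base and to use finitely many different lifts on different pieces. We thus obtain a solution whose image $H$ contains the images of all local lifts at these places.

The group $H$ is normalized by $E$ and satisfies $HE=B$, so it is normal. If $H\neq B$, then $B=H\times E$. But $I_v$ has a quotient of every prime order. Multiplying a local lift by a nontrivial homomorphism $I_v\to E$ then gives a lift whose image is not contained in $H$. This contradiction shows that $H=B$.\qed

\section{Closing remarks}\label{closing}

\underline{1. {\em Thin sets}}

\medskip\noindent
Let $P$ have positive density, and let $\omega(x)\ge0$ increase to infinity, however slowly. In proposition \ref{forms} it suffices to consider integral $Y$ and cones with rational boundary rays. So there are only countably many requirements. Each is met using at most $2m$ primes, and these can be taken beyond any bound. Treating the requirements in turn, we obtain a subset $P'\subset P$ which has at most $\omega(x)$ elements below $x$ and still satisfies proposition \ref{forms}.

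Theorems \ref{gen} and \ref{points} hold for $P'$. Theorems \ref{ret}, \ref{coh} and \ref{free} hold for every $k$ and every $S$ containing the primes above $P'$. Thus no rate of growth of an infinite set $S$ is necessary for the free product decomposition.

\bigskip\noindent
\underline{2. {\em Finite sets}}

\medskip\noindent
Some hypothesis on $S$ is needed. For $k=\Q$, $S=\varnothing$ and $T=\{\infty\}$, the group $G(k_T|k_S)$ is trivial. For finite $S$, our argument breaks down only at proposition \ref{forms}, which contradicts the finiteness of the set of solutions of the $S$-unit equation. The constructions of lemma \ref{start} and proposition \ref{fold} do not involve $P$. It remains open whether the decomposition can hold for a large finite set $S$.

\begin{thebibliography}{ACGH}
\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, {\em Geometry of algebraic curves I}. Springer 1985.
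\bibitem[BS]{BS} L. Bary-Soroker, T. Schlank, {\em Sieves and the minimal ramification problem}. J. Inst. Math. Jussieu 19 (2020).
\bibitem[Bk]{Bk} S. Beckmann, {\em On extensions of number fields obtained by specializing branched coverings}. J. reine angew. Math. 419 (1991).
\bibitem[Be]{Be} G. V. Belyi, {\em On Galois extensions of a maximal cyclotomic field}. Izv. Akad. Nauk SSSR 43 (1979).
\bibitem[BQ]{BQ} F. Bogomolov, J. Qian, {\em On contraction of algebraic points}. Bull. Korean Math. Soc. 54 (2017).
\bibitem[BT]{BT} F. Bogomolov, Y. Tschinkel, {\em Couniformization of curves over number fields}. In: Geometric methods in algebra and number theory, Birkh\"auser 2005.
\bibitem[CC]{CC} G. Chenevier, L. Clozel, {\em Corps de nombres peu ramifi\'es et formes automorphes autoduales}. J. Amer. Math. Soc. 22 (2009).
\bibitem[FHV]{FHV} M. Fried, D. Haran, H. V\"olklein, {\em Absolute Galois group of the totally real numbers}. C. R. Acad. Sci. Paris 317 (1993).
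\bibitem[GT1]{GT1} B. Green, T. Tao, {\em Linear equations in primes}. Ann. of Math. 171 (2010).
\bibitem[GT2]{GT2} B. Green, T. Tao, {\em The M\"obius function is strongly orthogonal to nilsequences}. Ann. of Math. 175 (2012).
\bibitem[GT3]{GT3} B. Green, T. Tao, {\em The quantitative behaviour of polynomial orbits on nilmanifolds}. Ann. of Math. 175 (2012).
\bibitem[GTZ]{GTZ} B. Green, T. Tao, T. Ziegler, {\em An inverse theorem for the Gowers $U^{s+1}[N]$-norm}. Ann. of Math. 176 (2012).
\bibitem[I]{I} A. Ivanov, {\em Stable sets of primes in number fields}. Algebra Number Theory 10 (2016).
\bibitem[M]{M} L. Matthiesen, {\em Linear correlations of multiplicative functions}. Proc. London Math. Soc. 121 (2020).
\bibitem[MB]{MB} L. Moret-Bailly, {\em Groupes de Picard et probl\`emes de Skolem II}. Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
\bibitem[Nk]{Nk} J. Neukirch, {\em Einbettungsprobleme mit lokaler Vorgabe und freie Produkte lokaler Galoisgruppen}. J. reine angew. Math. 259 (1973).
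\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt, K. Wingberg, {\em Cohomology of number fields}. 2nd ed., Springer 2008.
\bibitem[N]{N} O. Neumann, {\em On $p$-closed number fields and an analogue of Riemann's existence theorem}. In: Algebraic number fields, Academic Press 1977.
\bibitem[P]{P} F. Pop, {\em Embedding problems over large fields}. Ann. of Math. 144 (1996).
\bibitem[S1]{S} A. Schmidt, {\em On the relation between $2$ and $\infty$ in Galois cohomology of number fields}. Compositio Math. 133 (2002).
\bibitem[S2]{S2} A. Schmidt, {\em \"Uber Pro-$p$-Fundamentalgruppen markierter arithmetischer Kurven}. J. reine angew. Math. 640 (2010).
\end{thebibliography}
\end{document}
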